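\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\title{Growth rates of vectors in the multiplicative ergodic theorem for von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider products, along an ergodic orbit, of operators affiliated with a semifinite von Neumann algebra. We prove a conjecture of Bowen, Hayes and Lin \cite{BHL}: after removing a projection of arbitrarily small trace, every vector has an exact exponential growth rate, given by the limit operator. When the trace is finite, the factors need not be invertible and a first logarithmic moment suffices. As a consequence, the Haagerup--Schultz subspace of any operator in a II$_1$ factor, for any closed set, is the closure of the corresponding local spectral subspace.
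\end{abstract}

\bigskip
\noindent {\it Keywords}: multiplicative ergodic theorem, Lyapunov exponents, generalized singular values, Brown measure, local spectrum, Bishop operators

\bigskip
\noindent {\it 2020 Mathematics Subject Classification}: 37H15, 46L51, 47A11

\newpage

\section{Introduction}

Let $\M$ be a von Neumann algebra on a separable Hilbert space $\HH$, with a faithful normal semifinite trace $\tau$. We denote by $L^0(\M)$ the $*$-algebra of $\tau$-measurable operators, whose basic properties can be found in \cite{FK}. We write $\|a\|_2=\tau(a^*a)^{1/2}$, and we set $\|a\xi\|=+\infty$ when the vector $\xi$ is outside the domain of $a$.

Let $\theta$ be an ergodic measure-preserving transformation, not necessarily invertible, of a standard probability space $(X,m)$. Let $A:X\to L^0(\M)$ be a measurable field, which means that the projection onto the graph of $A(x)$ is weakly measurable in $x$. Algebraic operations and Borel functional calculus preserve measurability, see \cite{Nussbaum}. This paper is about the cocycle
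\[
c_n(x)=A(\theta^{n-1}x)\cdots A(\theta x)A(x), \qquad c_0(x)=1 .
\]

For matrices, the theorem of Oseledets \cite{Oseledets} makes two assertions. The operators $|c_n(x)|^{1/n}$ converge to a limit $\Lambda(x)$, and every vector grows under $c_n(x)$ at the same exponential rate as under $\Lambda(x)^n$. Ruelle \cite{Ruelle} extended both assertions to Hilbert space under compactness assumptions, which make the exponents discrete. Bowen, Hayes and Lin found a version which allows a continuum of exponents, by applying the geometric ergodic theorem of Karlsson and Margulis \cite{KM}. Their hypothesis is that
\begin{equation}\label{hypB}
A(x) \textnormal{ is invertible in } L^0(\M) \quad\textnormal{and}\quad \int_X \big\| \ln |A(x)| \big\|_2 \dd m(x)<\infty .
\end{equation}
In this setting the second assertion fails for some vectors, and the following notion takes the place of ``every vector''.

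\begin{definition}
A linear subspace $V\subseteq \HH$ is essentially dense if for every $\varepsilon>0$ there is a projection $p\in\M$ with $\tau(1-p)<\varepsilon$ and $p\HH\subseteq V$.
\end{definition}

\begin{theorem}[Bowen, Hayes and Lin \cite{BHL}]\label{thm_BHL}
Let $\HH=L^2(\M,\tau)$ and suppose that \eqref{hypB} holds. For almost every $x$ the operators $|c_n(x)|^{1/n}$ converge in measure to a positive operator $\Lambda(x)$, and for all $\xi$ in an essentially dense subspace
\begin{equation}\label{eq_liminf}
\liminf_{n\to\infty} \frac1n \ln \|c_n(x)\xi\| = \lim_{n\to\infty} \frac1n \ln \|\Lambda(x)^n \xi\| .
\end{equation}
\end{theorem}

It is conjectured in \cite{BHL} that the lower limit in \eqref{eq_liminf} can be replaced by a limit. The difference matters: a vector with a negative exponent is only known from \eqref{eq_liminf} to be small along a subsequence of times, and its orbit might be unbounded. To the best of our knowledge the conjecture has remained open.

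The same question arises for the powers of a single operator $T$ in a II$_1$ factor. Haagerup and Schultz \cite{HS} proved that $|T^n|^{1/n}$ converges, and attached a hyperinvariant subspace to every Borel subset of $\C$; see \cite{DSZ} for unbounded operators. Their subspace for the disc $\{|z|\le\rho\}$ consists of the limits of sequences $\xi_n$ with $\limsup\|T^n\xi_n\|^{1/n}\le\rho$, so the vector is allowed to change with $n$. They identified their subspaces with those of local spectral theory in the case of decomposable $T$ (Section 9 of \cite{HS}).

We prove the conjecture in full, and we also obtain its conclusion for non-invertible cocycles under a first moment condition when the trace is finite or the factors are $\tau$-compact. We then describe the Haagerup--Schultz subspaces in local spectral terms for every $T$, and apply this to weighted rotations. Theorem \ref{thm_BHL} is not used, and \cite{HS} is needed only for the two applications.

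The proof bears some resemblance to the work of Hubalek and Kuznetsov \cite{HK} on the supremum of a stable process. They deal with a series whose terms contain the products $\prod_{l\le k}|\csc(\pi l\alpha)|$ along an orbit of a rotation. The single factors are unbounded, but the exponential rate of the product is the mean of their logarithm. By inserting such rates into an iterated first-order functional equation, they turn an asymptotic statement into the convergence of a series. A similar step occurs here for non-commuting factors, with products of singular values in place of products of cosecants. Their Mellin transform has no counterpart here: our series is the one which defines the Lyapunov norm of Pesin \cite{Pesin}. The use of the subadditive ergodic theorem for singular values goes back to Raghunathan \cite{Raghunathan}, and in the scalar case our main estimate is close to Garsia's proof \cite{Garsia} of the maximal ergodic theorem.

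\section{Main Results}

For $a\in L^0(\M)$, $\rho\ge0$ and $s>0$, the distribution function and the generalized singular values of $a$ are
\[
d_\rho(a)=\tau\big(\one_{(\rho,\infty)}(|a|)\big), \qquad \mu_s(a)=\inf\{\rho\ge 0 : d_\rho(a)\le s\}.
\]

\begin{definition}
A measurable field $A$ is log-integrable if
\[
\int_X\int_0^1 \ln^+\mu_u(A(x))\dd u\dd m(x)<\infty .
\]
\end{definition}

When $\tau(1)<\infty$ this says that $\tau(\ln^+|A(x)|)$ is integrable.

We collect the facts about singular values that will be used; see Proposition 2.2, Lemma 2.5 and Theorem 4.2 in \cite{FK}. All projections below belong to $\M$. The function $s\mapsto\mu_s(a)=\mu_s(a^*)=\mu_s(a^*a)^{1/2}$ is non-increasing and right-continuous, and $0\le a\le b$ implies $\mu_s(a)\le\mu_s(b)$. For a projection $p$ we have
\begin{equation}\label{eq_dmu}
\mu_s(a)>\rho \iff d_\rho(a)>s, \qquad \|ap\|\le \rho \implies d_\rho(a)\le\tau(1-p).
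\end{equation}
Further, $\mu_s(bab')\le\|b\|\,\|b'\|\,\mu_s(a)$ and
\begin{equation}\label{eq_sumprod}
\mu_{s+u}(a+b)\le\mu_s(a)+\mu_u(b), \qquad \mu_{s+u}(ab)\le\mu_s(a)\mu_u(b).
\end{equation}
In particular, sums, products and adjoints of log-integrable fields are log-integrable. If $g$ is continuous and non-decreasing, $g(0)=0$ and $v\mapsto g(e^v)$ is convex, then
\begin{equation}\label{eq_FK}
\int_0^s g(\mu_u(ab))\dd u\le\int_0^s g\big(\mu_u(a)\mu_u(b)\big)\dd u .
\end{equation}
For operators with $\int_0^1\ln^+\mu_u(a)\dd u<\infty$ we put
\[
\Phi_s(a)=\int_0^s\ln\mu_u(a)\dd u\in[-\infty,\infty).
\]
Taking $g(y)=\ln^+(y/\delta)$ in \eqref{eq_FK} and letting $\delta\to0^+$ gives
\begin{equation}\label{eq_Horn}
\Phi_s(ab)\le\Phi_s(a)+\Phi_s(b).
\end{equation}

We will also use the standard inequalities $\tau(1-\bigwedge_k p_k)\le\sum_k\tau(1-p_k)$ and $\tau(q-q\wedge p)\le\tau(1-p)$ for projections. Finally, let $[a;q]$ denote the projection onto the kernel of $(1-q)a$. The left and right supports of $(1-q)a$ have equal traces, so
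\begin{equation}\label{eq_pullback}
\tau(1-[a;q])\le\tau(1-q), \qquad a\,[a;q]=q\,a\,[a;q].
\end{equation}

The following proposition defines the Lyapunov exponents $\lambda(s)$ and their counting function $N(t)$. It plays the part that Lemma 1 plays in \cite{HK}.

\begin{proposition}\label{prop_exp}
Let $A$ be log-integrable. Define
\[
\Phi(s)=\inf_{n\ge1}\frac1n\int_X\Phi_s(c_n(x))\dd m(x), \qquad s_0=\sup\{s>0:\Phi(s)>-\infty\},
\]
where $\sup\emptyset=0$.
\begin{itemize}
\item[(i)] There is a non-increasing right-continuous function $\lambda:(0,\infty)\to[-\infty,\infty)$ such that $\Phi(s)=\int_0^s\lambda(u)\dd u$ is finite for $s<s_0$, and $\lambda(s)=-\infty$ for $s\ge s_0$.
\item[(ii)] For almost every $x$ we have $n^{-1}\ln\mu_s(c_n(x))\to\lambda(s)$ for all $s$ outside a fixed countable set.
\item[(iii)] Let $N(t)$ be the Lebesgue measure of $\{s>0:\lambda(s)>t\}$. For almost every $x$ and all real $t$,
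\[
N(t)\le\liminf_{n\to\infty} d_{e^{nt}}(c_n(x))\le\limsup_{n\to\infty}\tau\big(\one_{[e^{nt},\infty)}(|c_n(x)|)\big)\le N(t-).
\]
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{eq_Horn} and Kingman's subadditive ergodic theorem \cite{Kingman}, the infimum defining $\Phi(s)$ is a limit, and for almost every $x$ we have $n^{-1}\Phi_s(c_n(x))\to\Phi(s)$ for all rational $s>0$. It follows that $\Phi$ is concave and that $\Phi(s)/s$ is non-increasing. For $0<u<s<s_0$,
\[
\frac us\,\Phi(s)\le\Phi(u)\le\int_X\int_0^u\ln^+\mu_v(A(x))\dd v\dd m(x),
\]
so $\Phi(0+)=0$ if $s_0>0$. We obtain (i) by taking $\lambda$ to be the right derivative of $\Phi$ on $(0,s_0)$.

The number $\ln\mu_s(c_n(x))$ lies between the difference quotients of $u\mapsto\Phi_u(c_n(x))$ over intervals to the right and to the left of $s$. Using intervals with rational endpoints, we get (ii) at every $s<s_0$ where $\lambda$ is continuous. For $s>s_0$ we choose a rational $u\in(s_0,s)$ and use $\ln\mu_s(c_n(x))\le\Phi_u(c_n(x))/u$.

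To prove (iii), take $s$ outside the exceptional set in (ii). If $s<N(t)$, then $\lambda(s)>t$, and \eqref{eq_dmu} gives $d_{e^{nt}}(c_n(x))>s$ for large $n$. If $s>N(t-)$, then $\lambda(s)<t'$ for some $t'<t$, and $d_{e^{nt'}}(c_n(x))\le s$ for large $n$.
\end{proof}

The function $N$ is non-increasing and right-continuous, and it tends to zero at $+\infty$. It is finite for $t>\lambda_\infty$, where $\lambda_\infty=\lim_{s\to\infty}\lambda(s)$. We call $t$ \emph{regular} if $N(t-)=N(t)<\infty$. All but countably many $t>\lambda_\infty$ are regular.

Observe that
\begin{equation}\label{eq_ess}
\lambda_\infty\le \frac1s\int_X\Phi_s(A(x))\dd m(x), \qquad s>0.
\end{equation}
By monotone convergence, $\lambda_\infty=-\infty$ if almost every $A(x)$ is \emph{$\tau$-compact}, that is, if $\mu_s(A(x))\to0$ as $s\to\infty$. When $\tau(1)<\infty$, every element of $L^0(\M)$ is $\tau$-compact.

We can now state the main result. Case (b) is the conjecture of \cite{BHL}.

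\begin{theorem}\label{thm_main}
Suppose that one of the following conditions holds:
\begin{itemize}
\item[(a)] $A$ is log-integrable and almost every $A(x)$ is $\tau$-compact;
\item[(b)] $A$ satisfies \eqref{hypB}.
\end{itemize}
Then the following statements are true for almost every $x$.
\begin{itemize}
\item[(i)] The operators $|c_n(x)|^{1/n}$ converge in measure to a positive operator $\Lambda(x)\in L^0(\M)$. The projections $P_t(x)=\one_{[0,e^t]}(\Lambda(x))$ satisfy
\begin{equation}\label{eq_inv}
A(x)P_t(x)=P_t(\theta x)A(x)P_t(x)
\end{equation}
for all real $t$.
\item[(ii)] For every $\varepsilon>0$ there is a projection $p$ with $\tau(1-p)<\varepsilon$, such that all the operators $c_n(x)p$ are bounded and
\[
\limsup_{n\to\infty}\frac1n\ln\big\|c_n(x)\,(p\wedge P_t(x))\big\|\le t, \qquad t\in\R .
\]
\item[(iii)] There is an essentially dense subspace, contained in the domain of every $c_n(x)$, all of whose vectors satisfy
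\begin{equation}\label{eq_main}
\lim_{n\to\infty}\frac1n\ln\|c_n(x)\xi\|=\lim_{n\to\infty}\frac1n\ln\|\Lambda(x)^n\xi\|\in[-\infty,+\infty].
\end{equation}
\end{itemize}
\end{theorem}

The proof rests on four lemmas. We often omit the argument $x$, and for a projection $p$ we write
\[
\gamma(p)=\limsup_{n\to\infty}\frac1n\ln\|c_n(x)p\|.
\]
The first lemma deals with the unboundedness of the single factors.

\begin{lemma}\label{lem_step}
Let $A$ be log-integrable. For almost every $x$ and every $\varepsilon>0$ there are a projection $r$ with $\tau(1-r)<\varepsilon$ and a constant $C\ge1$, such that all the operators $c_nr$ are bounded and
\[
\|c_{n+1}p\|\le Ce^{\varepsilon n}\|c_np\|
\]
for all $n\ge0$ and all projections $p\le r$.
\end{lemma}

\begin{proof}
We may take $\varepsilon$ rational. By \eqref{eq_dmu},
\[
\int_0^1\ln^+\mu_u(a)\dd u=\int_0^\infty\min\big(1,d_{e^v}(a)\big)\dd v .
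\]
Hence $\sum_{n\ge1}\min\big(1,d_{e^{\varepsilon n}}(A(\theta^nx))\big)$ has a finite integral, and it converges for almost every $x$. For such $x$ some tail of the series $\sum_n d_{e^{\varepsilon n}}(A(\theta^nx))$ converges. Since $d_\rho(a)\to0$ as $\rho\to\infty$ for each $a\in L^0(\M)$, dominated convergence gives $C\ge1$ with
\[
\sum_{n\ge0}d_{Ce^{\varepsilon n}}(A(\theta^nx))<\varepsilon .
\]
Put $q_n=\one_{[0,Ce^{\varepsilon n}]}(|A(\theta^nx)|)$ and $r=\bigwedge_{n\ge 0}[c_n;q_n]$. By \eqref{eq_pullback} we have $\tau(1-r)<\varepsilon$ and $c_{n+1}p=A(\theta^nx)q_n\,c_np$ for $p\le r$. Both claims follow.
\end{proof}

Proposition \ref{prop_exp} provides, for each large $n$, a projection of controlled co-trace on which $c_n$ has the expected size. This alone does not produce one projection that works for all $n$. For example, let $\M=L^\infty[0,1]$, let $J_n$ enumerate the dyadic intervals, and let $a_n=1+e^n\one_{J_n}$. For fixed $s\in(0,1)$ we have $\mu_s(a_n)=1$ for all large $n$. Yet for every non-zero projection $p$ we have $\|a_np\|>e^n$ infinitely often. Since the ergodic theorem comes with no rate, the traces of the exceptional projections need not be summable for a cocycle either.

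To control all times at once, we fix an integer $K\ge1$ and consider the partial sums
\[
h_j(x)=\sum_{n=0}^{j}c_{nK}(x)^*c_{nK}(x), \qquad j\ge0 .
\]
These fields are log-integrable, we have $1\le h_j\le h_{j+1}$, and the cocycle identity gives the functional equation
\begin{equation}\label{eq_func}
h_{j+1}(x)=1+c_K(x)^*\,h_j(\theta^Kx)\,c_K(x).
\end{equation}
The next lemma is the central step. If the series diverged on too large a subspace, the term $1$ in \eqref{eq_func} would become negligible there. The growth of the partial sums would then include the contribution of the negative exponents, which is incompatible with $h_j\ge1$.

\begin{lemma}\label{lem_key}
Let $A$ be log-integrable. For almost every $x$, every real $t$ and every $s>N(t-)$, there is a projection $p$ such that $\tau(1-p)<s$, all the operators $c_np$ are bounded, and $\gamma(p)<t$.
\end{lemma}

\begin{proof}
It is enough to fix rational numbers $t_0<t_1$ and $s>N(t_0)$, and to find for almost every $x$ such a projection with $\gamma(p)\le t_1$. Multiplying $A$ by a positive constant, we may assume that $t_0<0<t_1$.

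Choose $\sigma\in(N(t_0),s)$ with $\sigma\ne s_0$, and put
\[
\Psi=\int_0^\sigma\max(\lambda(u),0)\dd u .
\]
Then $\Phi(\sigma)<\Psi$. If $\sigma<s_0$, this holds because $\lambda\le t_0<0$ on $(N(t_0),\sigma)$. If $\sigma>s_0$, it holds because $\Phi(\sigma)=-\infty$. We fix $K$ such that
\begin{equation}\label{eq_K}
\int_X\Phi_\sigma(c_K(x))\dd m(x)<K\Psi .
\end{equation}

We claim that the set
\[
Y=\Big\{x\in X:\ \sup_j\mu_\sigma(h_j(x))<\infty\Big\}
\]
has positive measure. Suppose, on the contrary, that $\mu_\sigma(h_j(x))$ increases to infinity almost everywhere. Then $\sigma<\tau(1)$, so $\mu_u(h_j(x))\ge1$ for $0<u\le\sigma$, and the integrals
\[
I_j=\int_X\Phi_\sigma(h_j(x))\dd m(x)
\]
are finite and non-negative. By \eqref{eq_func},
\[
\mu_u(h_{j+1}(x))\le1+\mu_u\big(h_j(\theta^Kx)^{1/2}c_K(x)\big)^2 .
\]
Applying \eqref{eq_FK} with $g(y)=\ln(1+y^2)$, we obtain
\begin{align*}
\Phi_\sigma(h_{j+1}(x))&\le\int_0^\sigma\ln\Big(1+\mu_u(h_j(\theta^Kx))\,\mu_u(c_K(x))^2\Big)\dd u\\
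&=\Phi_\sigma(h_j(\theta^Kx))+\int_0^\sigma\ln\bigg(\mu_u(c_K(x))^2+\frac1{\mu_u(h_j(\theta^Kx))}\bigg)\dd u .
\end{align*}
The last integrand is at most $\ln(1+\mu_u(c_K(x))^2)$, which is integrable on $X\times(0,\sigma)$. As $j\to\infty$ it decreases to $2\ln\mu_u(c_K(x))$. We integrate over $X$ and use the invariance of $m$, monotone convergence and \eqref{eq_K}. This gives
\begin{equation}\label{eq_upper}
\limsup_{j\to\infty}(I_{j+1}-I_j)\le2\int_X\Phi_\sigma(c_K(x))\dd m(x)<2K\Psi .
\end{equation}
On the other hand, $h_j$ dominates both $1$ and $c_{jK}^*c_{jK}$. Thus $\ln\mu_u(h_j)\ge2\ln^+\mu_u(c_{jK})$ for $u\le\sigma$, and Proposition \ref{prop_exp}(ii) together with Fatou's lemma shows that
\[
\liminf_{j\to\infty}I_j/j\ge2K\Psi .
\]
This contradicts \eqref{eq_upper} and proves the claim.

Next we construct a projection at a point $y\in Y$. Let $L=\sup_j\mu_\sigma(h_j(y))$ and $p_j=\one_{[0,L]}(h_j(y))$. Then $\tau(1-p_j)\le\sigma$, and $\|c_{nK}(y)p_j\|\le\sqrt L$ for $n\le j$. Let $w\in\M$ be the weak operator limit of a subsequence of $(p_j)$. We have $0\le w\le1$, and $\tau(1-w)\le\sigma$ by lower semicontinuity of $\tau$. The graph of $c_{nK}(y)$ is weakly closed, so $\|c_{nK}(y)w\|\le\sqrt L$ for every $n$. Fix $\delta\in(0,1)$ with $\sigma/(1-\delta)<s$, and put $q(y)=\one_{[\delta,1]}(w)$. Then
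\begin{equation}\label{eq_q}
\tau(1-q(y))\le\frac{\sigma}{1-\delta}, \qquad \sup_{n\ge0}\|c_{nK}(y)q(y)\|\le\frac{\sqrt L}{\delta}.
\end{equation}

It remains to pass to almost every point and to all times. Choose $\varepsilon>0$ with $\varepsilon K<t_1$ and $\varepsilon+\sigma/(1-\delta)<s$. By ergodicity, for almost every $x$ there is $k\ge0$ such that $y=\theta^kx\in Y$. Take $r$ and $C$ from Lemma \ref{lem_step}, and put
\[
p=r\wedge[c_k(x);q(y)].
\]
By \eqref{eq_pullback} we have $\tau(1-p)<s$ and
\[
c_{k+nK}(x)p=c_{nK}(y)q(y)\,c_k(x)p .
\]
By \eqref{eq_q}, the norms of these operators are bounded by a constant $C'$ independent of $n$. Every time $i\ge k$ is reached from a time of the form $k+nK$ in fewer than $K$ steps. Lemma \ref{lem_step} therefore gives $\|c_i(x)p\|\le C'(Ce^{\varepsilon i})^K$, and so $\gamma(p)\le\varepsilon K<t_1$.
\end{proof}

Lemma \ref{lem_key} forces the spectral projections of $|c_n|^{1/n}$ to converge at all regular levels.

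\begin{lemma}\label{lem_flag}
Let $A$ be log-integrable and let $t$ be regular. There is a measurable field of projections $P_t(x)$ such that, for almost every $x$, we have $\tau(1-P_t)=N(t)$, the identity \eqref{eq_inv} holds, and
\begin{itemize}
\item[(i)] $\big\|\one_{[0,e^{nt}]}(|c_n|)-P_t\big\|_2\to0$ as $n\to\infty$;
\item[(ii)] for every $\varepsilon>0$ there is a projection $p\le P_t$ with $\tau(P_t-p)<\varepsilon$ and $\gamma(p)\le t$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $q_n=\one_{(e^{nt},\infty)}(|c_n|)$. By Proposition \ref{prop_exp}(iii), $\tau(q_n)\to N(t)$. Let $p$ be given by Lemma \ref{lem_key} with $s=N(t)+\varepsilon$. Since $e^{2nt}q_n\le c_n^*c_n$ and $\gamma(p)<t$,
\begin{equation}\label{eq_qp}
\|q_np\|\le e^{-nt}\|c_np\|\to0 .
\end{equation}
Therefore $\tau(q_npq_n)\le\tau(q_n)\|q_np\|^2\to0$, and
\[
\|q_n-(1-p)\|_2^2=\tau(1-p)-\tau(q_n)+2\tau(q_npq_n)\to\tau(1-p)-N(t)<\varepsilon .
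\]
As $\varepsilon$ is arbitrary, $(q_n)$ is a Cauchy sequence for $\|\cdot\|_2$. Being bounded, it also converges strongly. Its limit is a projection of trace $N(t)$, which we call $1-P_t$. This proves (i) and measurability. From \eqref{eq_qp} we get $p\le P_t$, and $\tau(P_t-p)=\tau(1-p)-N(t)<\varepsilon$, which proves (ii).

In the same way,
\[
\|q_n(\theta x)A(x)p\|\le e^{-nt}\|c_{n+1}(x)p\|\to0,
\]
so $(1-P_t(\theta x))A(x)p=0$. Letting $\varepsilon\to0$, we obtain \eqref{eq_inv}.
\end{proof}

This is all that is needed in case (a). In case (b) with infinite trace we have $N(t)=\infty$ for $t<0$, and the negative exponents require a further argument. We use the dual field $\hat A=(A^*)^{-1}$, and we mark all objects associated with it by a hat. Thus $\hat c_n=(c_n^*)^{-1}$ and $|\hat c_n|=|c_n|^{-1}$. Under \eqref{hypB}, the Cauchy--Schwarz inequality gives
\[
\int_0^s\ln^+\mu_u(a)\dd u\le\sqrt s\,\big\|\ln|A(x)|\big\|_2 \qquad\textnormal{for } a=A(x) \textnormal{ and } a=\hat A(x).
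\]
So both fields are log-integrable, and \eqref{eq_ess} shows that $\lambda_\infty\le0$ and $\hat\lambda_\infty\le0$.

\begin{lemma}\label{lem_neg}
Suppose that \eqref{hypB} holds, that $t<0$, and that $b=-t$ is regular for $\hat A$. Then $P_t=1-\hat P_b$ satisfies \eqref{eq_inv} and statements (i) and (ii) of Lemma \ref{lem_flag} for almost every $x$.
\end{lemma}

\begin{proof}
We have $\one_{[0,e^{nt}]}(|c_n|)=\one_{[e^{nb},\infty)}(|\hat c_n|)$. By Proposition \ref{prop_exp}(iii), the spectral projection of $|\hat c_n|$ at the single point $e^{nb}$ has trace tending to zero. Hence (i) follows from Lemma \ref{lem_flag} for $\hat A$.

Write $q(x)=1-\hat P_b(x)$ and $\kappa=\tau(q(x))=\hat N(b)<\infty$. By \eqref{eq_inv} for $\hat A$, the dual cocycle is triangular: $\hat c_n=Q_n+S_n+B_n$, where
\begin{align*}
Q_n&=q(\theta^nx)\,\hat c_n=q(\theta^nx)\,\hat c_n\,q(x),\\
S_n&=\hat c_n(1-q(x))=(1-q(\theta^nx))\,\hat c_n\,(1-q(x)),\\
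B_n&=(1-q(\theta^nx))\,\hat c_n\,q(x).
\end{align*}
For $n\ge1$, each of $Q_n$ and $D_n=Q_n+S_n$ is the cocycle generated by a log-integrable field. We denote the corresponding functions by $N_Q$, $N_D$, $\lambda_D$ and $\Phi_D$. Our first aim is to show that $N_Q(b)\ge\kappa$.

We remove the off-diagonal block by a rescaling which is familiar from the theory of matrix cocycles. For $0<\delta<1$, let $G(x)=q(x)+\delta(1-q(x))$. Then
\[
G(\theta^nx)\,\hat c_n(x)\,G(x)^{-1}=D_n+\delta B_n .
\]
The singular values of this cocycle differ from those of $\hat c_n$ by a factor between $\delta$ and $1/\delta$. It therefore has the same function $\hat\Phi$, and for every $n$
\[
n\hat\Phi(s)\le\int_X\Phi_s(D_n+\delta B_n)\dd m .
\]
By \eqref{eq_sumprod}, we have $\limsup_{\delta\to0}\mu_u(D_n+\delta B_n)\le\mu_u(D_n)$ at every continuity point of $u\mapsto\mu_u(D_n)$. We also have $\mu_u(D_n+\delta B_n)\le\mu_{u/2}(D_n)+\mu_{u/2}(B_n)$, which supplies an integrable majorant for the logarithm. Fatou's lemma now gives $n\hat\Phi(s)\le\int_X\Phi_s(D_n)\dd m$, and so
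\begin{equation}\label{eq_PhiD}
\hat\Phi(s)\le\Phi_D(s), \qquad s>0 .
\end{equation}

The operators $Q_n$ and $S_n$ have orthogonal left supports and orthogonal right supports. Hence $d_\rho(D_n)=d_\rho(Q_n)+d_\rho(S_n)$, while $d_\rho(Q_n)\le d_\rho(\hat c_n)$. For $v>b$, Lemma \ref{lem_flag}(ii) for $\hat A$ and \eqref{eq_dmu} show that $d_{e^{nv}}(S_n)\to0$. Proposition \ref{prop_exp}(iii) and right-continuity then give
\begin{equation}\label{eq_ND}
N_D(v)\le\min\big(N_Q(v),\hat N(v)\big), \qquad v\ge b .
\end{equation}
If $s<\kappa$, then $\hat\lambda(s)>b$, and \eqref{eq_ND} with $v=\hat\lambda(s)$ gives $N_D(v)\le s$. Thus $\lambda_D(s)\le\hat\lambda(s)$. Comparing with \eqref{eq_PhiD}, we conclude that $\lambda_D=\hat\lambda>b$ almost everywhere on $(0,\kappa)$. It follows that $N_Q(b)\ge N_D(b)\ge\kappa$.

We now return to the original cocycle. The operator $Q_n^*=c_n^{-1}q(\theta^nx)$ has right support $q(\theta^nx)$. Its left support lies below $q(x)$ and has the same finite trace $\kappa$, so it equals $q(x)$. From $c_nQ_n^*=q(\theta^nx)$ we therefore get
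\[
(1-q(\theta^nx))\,c_n\,q(x)=0 .
\]
This proves \eqref{eq_inv}. It also shows that $c_n(x)q(x)$, $n\ge1$, is the cocycle generated by the log-integrable field $A(x)q(x)$.

Let $Q_n=U_n|Q_n|$ be the polar decomposition. Then $c_n|Q_n|=c_nQ_n^*U_n=U_n$ is a contraction. Consequently the projection $r_n=\one_{(e^{nb},\infty)}(|Q_n|)\le q(x)$ satisfies $\|c_nr_n\|\le e^{nt}$. Since $N_Q(b)\ge\kappa$, we have $\tau(r_n)\to\kappa$, and by \eqref{eq_dmu}
\[
d_{e^{nt}}(c_nq)\le\tau(q-r_n)\to0 .
\]
So the counting function of the field $Aq$ vanishes at $t$. Applying Lemma \ref{lem_key} to this field, we find for each $k\ge1$ a projection $p_k$ with
\[
\tau(1-p_k)<\varepsilon2^{-k}, \qquad \limsup_{n\to\infty}\frac1n\ln\|c_nqp_k\|<t+\frac1k .
\]
The projection $p=q\wedge\bigwedge_kp_k$ satisfies (ii).
\end{proof}

\medskip
{\it Proof of Theorem \ref{thm_main}:}
In case (a) we have $\lambda_\infty=-\infty$, and Lemma \ref{lem_flag} applies to all but countably many real $t$. In case (b) it applies to all but countably many $t>0$, and Lemma \ref{lem_neg} applies to all but countably many $t<0$. We fix a countable dense set $\Sigma=\{t_1,t_2,\dots\}$ of such levels. We discard a null set, so that Lemma \ref{lem_step} and the conclusions at all these levels hold at $x$ and at $\theta x$.

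By Lemma \ref{lem_flag}(i), the family $(P_t)_{t\in\Sigma}$ is non-decreasing. It is right-continuous along $\Sigma$, because $N$ and $\hat N$ are continuous at their regular points. Moreover, $\tau(1-P_t)\to0$ as $t\to+\infty$. Hence there is a unique positive $\Lambda\in L^0(\M)$ with $P_t=\one_{[0,e^t]}(\Lambda)$ for $t\in\Sigma$. We use this formula to define $P_t$ for all real $t$. Each $P_t$ is the infimum of those $P_{t_k}$ with $t_k>t$, so \eqref{eq_inv} extends from $\Sigma$ to $\R$.

Given $\varepsilon>0$, choose $0=\rho_0<\rho_1<\dots<\rho_l$ such that $\rho_i-\rho_{i-1}<\varepsilon$ and $\ln\rho_i\in\Sigma$ for $i\ge1$, and such that $d_{\rho_l}(\Lambda)<\varepsilon$. The step function
\[
g=\sum_{i=1}^l(\rho_i-\rho_{i-1})\one_{(\rho_i,\infty)}
\]
satisfies $|y-g(y)|<\varepsilon$ on $[0,\rho_l]$. Thus $d_\varepsilon(a-g(a))<\varepsilon$ for $a=\Lambda$, and also for $a=|c_n|^{1/n}$ with $n$ large. Since $\|g(|c_n|^{1/n})-g(\Lambda)\|_2\to0$, we conclude that $|c_n|^{1/n}\to\Lambda$ in measure. This proves (i).

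For each $k$ choose $p_k\le P_{t_k}$ with $\tau(P_{t_k}-p_k)<\varepsilon2^{-k-1}$ and $\gamma(p_k)\le t_k$. Take $r$ from Lemma \ref{lem_step} with $\tau(1-r)<\varepsilon/2$, and put
\[
p=r\wedge\bigwedge_{k\ge1}\big(p_k+1-P_{t_k}\big).
\]
Then $\tau(1-p)<\varepsilon$ and all the operators $c_np$ are bounded. Whenever $t_k>t$ we have $p\wedge P_t\le p_k$. Therefore $\gamma(p\wedge P_t)\le t$, which proves (ii).

Now let $\xi\in p\HH$. By the spectral theorem, the right-hand side of \eqref{eq_main} equals
\[
\chi=\inf\{t\in\R:\ \xi\in P_t\HH\},
\]
where $\inf\emptyset=+\infty$. Part (ii) gives $\limsup n^{-1}\ln\|c_n\xi\|\le\chi$. For $t\in\Sigma$ with $t<\chi$ we have
\[
e^{-nt}\|c_n\xi\|\ge\big\|\one_{(e^{nt},\infty)}(|c_n|)\xi\big\|\to\|(1-P_t)\xi\|>0,
\]
so $\liminf n^{-1}\ln\|c_n\xi\|\ge\chi$. Thus \eqref{eq_main} holds on $p\HH$. Finally, let $p^{(i)}$ be the projection constructed for $\varepsilon=2^{-i}$. The ranges of the projections $\bigwedge_{i\ge j}p^{(i)}$ increase with $j$, and their union is the essentially dense subspace required in (iii).
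\qed

\medskip
We turn to the powers of a single operator. For a bounded operator $T$ and a closed set $F\subseteq\C$, let $\HH_T(F)$ be the set of all vectors $\xi$ for which there is an analytic function $u:\C\setminus F\to\HH$ satisfying
\[
(T-z)u(z)=\xi, \qquad z\in\C\setminus F .
\]
This is the local spectral subspace in its ``glocal'' form, see \cite{LN}. It is invariant under every operator that commutes with $T$, but it need not be closed.

Suppose now that $\M$ is a II$_1$ factor with $\tau(1)=1$ and that $T\in\M$. The Brown measure of $T$ is the probability measure $\nu_T$ determined by
\[
\tau(\ln|T-z|)=\int_\C\ln|w-z|\dd\nu_T(w), \qquad z\in\C .
\]
We need three results of Haagerup and Schultz (Sections 1, 2 and 7 of \cite{HS}).
\begin{itemize}
\item[(H1)] The spectral distribution of $|T^n|^{1/n}$ converges weakly to the image of $\nu_T$ under $w\mapsto|w|$.
\item[(H2)] For closed $F$ there is a largest $T$-invariant projection $\Pi_T(F)\in\M$ such that the restriction of $T$ to its range has Brown measure concentrated on $F$. Its trace is $\nu_T(F)$.
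\item[(H3)] Write $\C\setminus F$ as a countable union of open discs. Then $\xi\in\Pi_T(F)\HH$ if and only if, for each of these discs $\{w:|w-z|<\rho\}$, there are vectors $\eta_n$ with $(T-z)^n\eta_n\to\xi$ and $\limsup\|\eta_n\|^{1/n}\le1/\rho$.
\end{itemize}

\begin{corollary}\label{cor_HS}
Let $T$ belong to a II$_1$ factor and let $F\subseteq\C$ be closed. Then $\Pi_T(F)\HH$ is the closure of $\HH_T(F)$. More precisely, for every $\varepsilon>0$ there is a projection $p\le\Pi_T(F)$ with $\tau(p)>\nu_T(F)-\varepsilon$ and $p\HH\subseteq\HH_T(F)$.
\end{corollary}

\begin{proof}
Let $\xi\in\HH_T(F)$, and expand $u(w)=\sum_{n\ge0}u_n(w-z)^n$ in a disc of radius $\rho$ disjoint from $F$. Then $(T-z)^{n+1}u_n=\xi$ and $\limsup\|u_n\|^{1/n}\le1/\rho$. By (H3), $\xi\in\Pi_T(F)\HH$.

For the converse we may assume that $F\ne\C$ and $\Pi_T(F)\ne0$. After restricting to the range of $\Pi_T(F)$, we may assume that $\nu_T$ is concentrated on $F$. Let $z\notin F$, and let $\rho$ be the distance from $z$ to $F$. Since $\tau(\ln|T-z|)>-\infty$, the operator $T-z$ is injective and has an inverse $R\in L^0(\M)$ with $\tau(\ln^+|R|)<\infty$.

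We regard $R$ as a field over a one-point space. By (H1) for $T-z$, we have $d_{e^{nt}}(R^n)\to0$ for every $t>-\ln\rho$. Thus $N(t)=0$ for these $t$, and Lemma \ref{lem_key} gives a projection $p_z$, with $\tau(1-p_z)$ as small as we please, such that
\[
\limsup_{n\to\infty}\|R^np_z\|^{1/n}\le2/\rho
\]
and all the operators $R^np_z$ are bounded. For $\xi\in p_z\HH$ the series
\[
u(w)=\sum_{n\ge0}(w-z)^nR^{n+1}\xi
\]
converges in the disc $|w-z|<\rho/2$ and satisfies $(T-w)u(w)=\xi$.

Cover $\C\setminus F$ by countably many such discs with centres $z_k$. Choose the projections so that $\tau(1-p_{z_k})<\varepsilon2^{-k}$, and put $p=\bigwedge_{k\ge1}p_{z_k}$. For $\xi\in p\HH$ the local solutions agree on overlaps, because $T-w$ is injective for $w\notin F$. Hence $\xi\in\HH_T(F)$.
\end{proof}

Our second application brings us back to products along an irrational rotation. For irrational $\alpha$ and $\varphi\in L^\infty[0,1)$, consider the Bishop-type operator
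\[
Wf(x)=\varphi(x)f(\{x+\alpha\})
\]
on $L^2[0,1)$. For $\varphi(x)=x$, Davie \cite{Davie} found hyperinvariant subspaces when $\alpha$ is not a Liouville number. Chamizo, Gallardo-Guti\'errez, Monsalve-L\'opez and Ubis \cite{CGMU} weakened this condition to $\ln q_{j+1}=O(q_j/\ln^3q_j)$, where $q_j$ are the denominators of the convergents of $\alpha$. Their condition still excludes the exceptional numbers of \cite{HK}, and they proposed local spectral subspaces as a way to reach the remaining $\alpha$. Hyperinvariant subspaces for all $\alpha$ were obtained very recently by Gallardo-Guti\'errez and Monsalve L\'opez \cite{GM} and by Tcaciuc \cite{Tcaciuc}, who also treats $L^p$ and more general weights. What we add is that the local spectral subspaces themselves are non-trivial.

\begin{corollary}\label{cor_Bishop}
Let $\alpha$ be irrational, let $\ln|\varphi|$ be integrable, and put $\rho=\exp\int_0^1\ln|\varphi(x)|\dd x$. Let $I$ be a closed arc of positive length on the circle $|z|=\rho$, other than the whole circle. Then $\HH_W(I)$ is neither zero nor dense in $L^2[0,1)$.
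\end{corollary}

\begin{proof}
Let $\mathbb T$ be the unit circle. On $L^2(\mathbb T;L^2[0,1))$ define $(T\xi)(\omega)=\omega W\xi(\omega)$. Taking Fourier series in $\omega$, we see that $T$ belongs to the II$_1$ factor $L^\infty[0,1)\rtimes_\alpha\mathbb Z$. The operator $|T^n|$ is multiplication by $\prod_{l=1}^n|\varphi(\{x-l\alpha\})|$. By Birkhoff's theorem and (H1), $\nu_T$ is concentrated on the circle $|z|=\rho$. Conjugation by the multiplier $e^{2\pi ix}$ shows that $W$ is unitarily equivalent to $e^{2\pi i\alpha}W$, and that $\nu_T$ is invariant under rotation through $2\pi\alpha$. Thus $\nu_T$ is uniform on this circle.

Let $I'$ be a closed arc of positive length in the interior of $I$. By Corollary \ref{cor_HS} there is a non-zero $\xi\in\HH_T(I')$. Let $u$ be the corresponding analytic function, and cover $\C\setminus I'$ by countably many discs on whose closures the Taylor series of $u$ converge absolutely. For almost every $\omega$, these series converge absolutely in $L^2[0,1)$ when evaluated at $\omega$. For almost every $\omega$ their sums also agree on overlaps and solve $(\omega W-z)u(z)(\omega)=\xi(\omega)$, since it suffices to check this at countably many points $z$.

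It follows that $\HH_W(\omega^{-1}I')\ne\{0\}$ for some $\omega\in\mathbb T$. By the unitary equivalence above, the same is true for all the arcs $e^{2\pi ik\alpha}\omega^{-1}I'$ with $k\in\mathbb Z$. One of these arcs is contained in $I$, so $\HH_W(I)\ne\{0\}$.

The adjoint $W^*$ is an operator of the same form with the same $\rho$. Take a closed arc $J$ of positive length disjoint from $I$, and a non-zero $g\in\HH_{W^*}(\{\bar z:z\in J\})$ with analytic function $v$. Let $f\in\HH_W(I)$ have analytic function $u$. For $z\notin I\cup J$,
\[
\langle u(z),g\rangle=\langle u(z),(W-z)^*v(\bar z)\rangle=\langle f,v(\bar z)\rangle .
\]
The left side is analytic outside $I$ and the right side is analytic outside $J$, so together they define an entire function. At infinity this function equals $-\langle f,g\rangle/z+O(z^{-2})$. By Liouville's theorem $\langle f,g\rangle=0$, and so $\HH_W(I)$ is not dense.
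\end{proof}

\medskip
We end with the limits of these results. One cannot take $\varepsilon=0$ in Theorem \ref{thm_main}, even for the powers of a contraction. Let $T$ be the direct sum of the nilpotent Jordan blocks of sizes $k=1,2,\dots$, viewed in the finite algebra $\prod_kM_k(\C)$ acting on $\bigoplus_k\C^k$. Then $\Lambda=0$. If the $k$-th component of $\xi$ is $1/k$ times the cyclic basis vector of the $k$-th block, then $1/(n+1)\le\|T^n\xi\|\le\|\xi\|$. So this vector has growth rate $0$ instead of $-\infty$.

If $A$ is log-integrable but satisfies neither (a) nor (b), Lemma \ref{lem_flag} still gives the invariant projections and the growth bounds at all regular levels above $\lambda_\infty$. For $\M=B(\HH)$ this is the quasi-compact situation of \cite{Ruelle}. A full limit operator need not exist in this generality, since there are bounded operators on Hilbert space for which $|T^n|^{1/n}$ does not converge strongly (Example 8.4 in \cite{HS}).

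Finally, Corollary \ref{cor_Bishop} says nothing about weights with $\int_0^1\ln|\varphi(x)|\dd x=-\infty$. In that case all exponents equal $-\infty$ and the family $P_t$ is trivial. The examples of \cite{OpenAI} show that the operator $T$ may then have no non-trivial invariant projection in the factor at all.

\end{document}
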